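# Branching random walks with selection: boundary corrections and the speed of the front

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a branching random walk with bounded displacements in which only the $N$ rightmost particles survive each generation. In the standard normalization, and for non-lattice displacements, we prove that its speed is
$$-\frac{\pi^2\sigma^2}{2\,(\log N+3\log\log N+c+o(1))^2}.$$
The term $3\log\log N$ was conjectured by Brunet, Derrida, Mueller and Munier in 2006. We identify $c$ in terms of the derivative martingale and two limiting overshoots. We also obtain their predicted generating function for the position of the front. For lattice displacements the formula holds with $O(1)$ in place of $c+o(1)$. The proof compares the particle system with a Dirichlet problem on an interval whose endpoints are shifted, following the boundary correction of Gobet and Menozzi for stopped diffusions.

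## 1 Introduction

### 1.1 Statement of the problem

Start with $N$ particles at the origin. In each generation, a particle at $x$ is replaced by children at $x+\xi_1,\dots,x+\xi_J$, using an independent copy of a random vector $(\xi_1,\dots,\xi_J)$ of random length. Only the $N$ rightmost children are kept. We call this process the $N$-BRW, and write $X_n$ for its configuration and $M_n=\max X_n$.

Let $\Lambda(z)=\log\mathbb E\sum_j e^{z\xi_j}$, and suppose that $\Lambda(\theta)/\theta$ attains its minimum over $\theta>0$ at some $\theta^*$. Replacing $\xi_j$ by $\theta^*\xi_j-\Lambda(\theta^*)$ gives
$$\mathbb E\sum_j e^{\xi_j}=1,\qquad \mathbb E\sum_j\xi_je^{\xi_j}=0,\qquad \sigma^2:=\mathbb E\sum_j\xi_j^2e^{\xi_j}>0. \tag{1.1}$$
Without selection the speed is then zero. We study
$$v_N=\lim_{n\to\infty}\frac{\mathbb EM_n}{n},\qquad v_N(\beta)=\lim_{n\to\infty}\frac1{\beta n}\log\mathbb E\,e^{\beta M_n}\quad(\beta\ne0).$$

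Brunet, Derrida, Mueller and Munier [BDMM06, BDMM07], refining [BD97], conjectured that
$$v_N=-\frac{\pi^2\sigma^2}{2\log^2N}+(3+o(1))\,\pi^2\sigma^2\,\frac{\log\log N}{\log^3N}. \tag{1.2}$$
They also predicted the cumulants of the position. In terms of the generating function, their prediction reads
$$\beta\,\big(v_N(\beta)-v_N\big)\sim\frac{\pi^2\sigma^2}{\log^3N}\sum_{n\ge2}\zeta(n)\beta^n,\qquad 0<|\beta|<1. \tag{1.3}$$
We prove (1.2) and (1.3), and we find the term of order $\log^{-3}N$ in $v_N$ (Theorems 2.3 and 2.4).

### 1.2 Contribution of the paper

Gobet and Menozzi [GM10] showed that the bias of a discretely stopped diffusion is governed by a limiting overshoot. They cancel it by moving the boundary and using the sensitivity of the Dirichlet problem to its domain. The idea goes back, in dimension one, to [Sie79] and [BGK97].

Here the domain is an interval of length $L\sim\log N$. Its speed is about $-\pi^2\sigma^2/(2L^2)$, so the sensitivity is $\pi^2\sigma^2/L^3$. The proof has three steps.

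1. We solve half-line problems at both ends and read the two boundary shifts from renewal theory. This yields sub- and supersolutions whose effective length is accurate to $o(1)$.
2. For the upper bound, we never locate the leftmost particle. We use a supersolution with a defect of order $e^{-L}$ per particle, and only the fact that there are $N$ particles. Balancing $Ne^{-L}$ against $L^{-3}$ gives $L\approx\log N+3\log\log N$.
3. For the lower bound, we kill particles at a barrier placed so that slightly fewer than $N$ are typically alive. A second moment estimate bounds what selection removes in addition.

The constants in the two bounds coincide.

### 1.3 Comparison with results in the literature

Bérard and Gouéré [BG10] proved the first term of (1.2), and Mallein [Mal18] extended it to general reproduction laws. For the noisy Fisher–KPP equation, Mueller, Mytnik and Quastel [MMQ11] obtained an error of the order of the second term, without its coefficient.

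The length $\log N+3\log\log N$ appears rigorously in the work of Berestycki, Berestycki and Schweinsberg [BBS13] on branching Brownian motion with absorption. The closest result is Maillard's [Mai16]. For branching Brownian motion with selection, started from a suitable profile, he proves convergence in law of the recentred position to a Lévy process on the time scale $\log^3N$. That statement does not determine the speed, for which time tends to infinity first. We know of no earlier proof of (1.2) or (1.3).

Several tools are borrowed. The monotone coupling is that of [BG10]. The sums $Z$ and $Y$, their moment estimates in a strip, and the appearance of stable laws follow [BBS13]. Sub- and supersolutions built from complex exponentials are used in [BG11]. The expansion (2.3) below is essentially contained in [BIM21].

### 1.4 Outline of the paper

Section 2 states the results and derives the expansions from a few technical estimates. These estimates are proved in Section 3. Section 4 treats lattice displacements.

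### 1.5 General notation and assumptions

#### 1.5.1 Assumptions

**(A)** Condition (1.1) holds, $\mathbb P(J\ge2)>0$, and for some constant $B$ we have $1\le J\le B$ and $|\xi_j|\le B$.

Let $S$ be the centred random walk defined by $\mathbb Ef(S_1)=\mathbb E\sum_je^{\xi_j}f(\xi_j)$.

**(NL)** The law of $S_1$ is not carried by any set $a+b\mathbb Z$.

Assumption (A) is always in force, and (NL) is in force until Section 4. Binary branching with uniform displacements satisfies both after normalization.

Constants $C$ depend only on the reproduction law, unless indicated otherwise. The notation $o(1)$ refers to $L\to\infty$ with the other parameters fixed. Limits are proved along arbitrary sequences of admissible initial configurations, and are therefore uniform in them.

#### 1.5.2 Comparison

Write $X\preceq X'$ if $X$ has at most as many points as $X'$ in every half-line $[y,\infty)$.

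**Lemma 1.1.** *Let $\mathcal X$ be obtained from a branching random walk by adapted deletion of particles, with at most $N$ particles at all times and $\mathcal X_0\preceq X_0$. It can be coupled with the $N$-BRW so that $\mathcal X_n\preceq X_n$ for all $n$.*

*Proof.* Give the $i$-th largest particles of both systems the same offspring vector. The two sets of children are then ordered. Any $N$ or fewer points of the smaller set lie below the $N$ rightmost points of the larger one. □

In particular, given $X_n$, the increment $M_{n+m}-M_n$ is stochastically smaller than $M_m$. So $v_N$ and $v_N(\beta)$ exist by Fekete's lemma.

#### 1.5.3 Operators

For $0\le\varepsilon\le1$ and $q$ with values in $[0,1]$, set
$$\mathcal P_\varepsilon f(x)=\mathbb E\sum_jf(x+\xi_j+\varepsilon),\qquad \mathcal T_\varepsilon q(x)=1-\mathbb E\prod_j\big(1-q(x+\xi_j+\varepsilon)\big).$$
Both operators are monotone, and
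$$0\le\mathcal P_\varepsilon q(x)-\mathcal T_\varepsilon q(x)\le B^2\sup_{|y-x|\le B+1}q(y)^2. \tag{1.4}$$

**Lemma 1.2.** *For small $k>0$ and $0\le\varepsilon\le Ck^2$, there are real numbers $\theta=1+O(k^2)$ and $r=\varepsilon-\sigma^2k^2/2+O(k^4)$ such that $\Lambda(\theta+ik)+\varepsilon(\theta+ik)=r$. Hence $\mathcal P_\varepsilon f=e^rf$ for $f(x)=e^{\theta x}\sin k(x+x_0)$. For $k=\pi/\ell$, one has $r=0$ at some value*
$$\varepsilon=\varepsilon(\ell)=\frac{\pi^2\sigma^2}{2\ell^2}+O(\ell^{-4}).$$

*Proof.* The imaginary part divided by $k$ is analytic and equals $\sigma^2(\theta-1)+\varepsilon+O((\theta-1)^2+k^2)$. The implicit function theorem gives $\theta$, and the real part gives $r$. The last claim follows by continuity in $\varepsilon$. □

#### 1.5.4 Classical facts

Let $H_->0$ be the size of the first strict descending ladder height of $S$, and $H_+\ge0$ the first weak ascending one. Let $m_\pm$ be their means and $U_\pm$ their renewal measures. Put $R_\pm(x)=m_\pm U_\pm[0,x]$, which vanishes for $x<0$. The following facts are in [Fel71, Ch. XI, XII, XVIII].

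- One has $m_+m_-=\sigma^2/2$.
- The function $R_-$ (resp. $R_+$) is harmonic for $S$ (resp. $-S$) killed on entering $(-\infty,0)$. For $x\ge 0$, $R_\pm(x)-x$ is the mean overshoot at that time.
- Under (NL), these overshoots converge in law as $x\to\infty$ to variables $O_\pm$ with densities $\mathbb P(H_\pm>y)/m_\pm$.
- If $\tau$ is the killing time of $S$, then
$$\mathbb E_x\sum_{t<\tau}f(S_t)=\int_{[0,x]}U_-(dz)\int U_+(dy)\,f(x-z+y). \tag{1.5}$$

We set
$$\rho=\mathbb EO_-,\qquad\nu=\frac2{\sigma^2\,\mathbb Ee^{-O_+}}.$$
Since $\mathbb Ee^{-O_+}=(1-\mathbb Ee^{-H_+})/m_+$, we have
$$\int e^{-y}U_+(dy)=\nu m_-,\qquad\int_0^\infty e^{-z}R_+(z)\,dz=\frac{\nu\sigma^2}2. \tag{1.6}$$

For the branching random walk without selection, the derivative martingale $\sum_{|u|=n}(-x_u)e^{x_u}$ converges to a limit $D\in(0,\infty)$. It satisfies $D\overset{d}{=}\sum_je^{\xi_j}D_j$ with independent copies $D_j$, and $1-\mathbb Ee^{-\lambda D}\sim\lambda\log(1/\lambda)$ as $\lambda\downarrow0$. See [BK04, BK05].

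#### 1.5.5 Blocks and weights

Given a large $L$ and a small $\delta>0$, let $T$ be an integer with $T\sim\delta L^3/(\pi^2\sigma^2)$. Then
$$\big(\varepsilon(L)-\varepsilon(L+y)\big)T=\delta y+o(1+|y|)\qquad\text{for }|y|\le\sqrt L. \tag{1.7}$$
In the *moving frame*, $\varepsilon(L)$ is added to every displacement. We write $\hat X_t=X_t+\varepsilon(L)t$. Finally, let
$$s(x)=\frac L\pi\sin\frac{\pi x}L\,\mathbf 1_{[0,L]}(x),\qquad w(x)=e^{x-L}s(x),$$
$$Z(X)=\sum_{x\in X}w(x),\qquad Y(X)=\sum_{x\in X}e^{x-L},\qquad\tilde Z(X)=\sum_{x\in X}e^{x-L}\max\big(s(x),\sqrt L\big).$$

## 2 Main results

### 2.1 Controls concerning the two boundaries

Define
$$h(x)=e^xR_-(x),\qquad V(x)=m_-\int(e^x-e^z)_+\,U_-(dz),\qquad Q(x)=1-\mathbb E\exp(-e^xD).$$

**Proposition 2.1 (Half-line problems).** *The following hold, where $o(1)$ refers to $x\to+\infty$ and $\kappa$ is a real constant:*
$$\mathcal P_0h=h\ \text{ on }[0,\infty),\qquad h(x)=e^x(x+\rho+o(1)), \tag{2.1}$$
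$$\mathcal P_0V\le V+1/\nu\ \text{ on }\mathbb R,\qquad V(x)=e^x(x+\rho-1+o(1)), \tag{2.2}$$
$$\mathcal T_0Q=Q\ \text{ on }\mathbb R,\qquad Q(-x)=e^{-x}(x+\kappa+o(1)). \tag{2.3}$$

We write $\chi=\kappa+\rho$ for the total boundary shift.

**Theorem 2.2 (Boundary correction).** *Fix $a\in\mathbb R$ and $\eta>0$, and set*
$$\ell^+=L+a+\chi-1+2\eta,\qquad\ell^-=L+a+\chi-2\eta,\qquad\mu=(1+\eta)\,e^{-L-a}/\nu.$$
*For large $L$ there are functions $q^\pm:\mathbb R\to[0,1]$, with $q^-=0$ on $(-\infty,0)$, such that*
$$1-\mathcal T_{\varepsilon(\ell^+)}q^+\ge(1-\mu)(1-q^+),\qquad\mathcal T_{\varepsilon(\ell^-)}q^-\ge q^-.$$
*Moreover, uniformly in $x\in\mathbb R$, in $L$ and in bounded $y$,*
$$q^\pm(x-y)=e^{-a-y}w(x)+O_{a,\eta}(e^{x-L}). \tag{2.4}$$

### 2.2 Expansion of the speed and of the generating function

Let $\psi=\Gamma'/\Gamma$, let $\gamma_E=-\psi(1)$ be Euler's constant, and put
$$c=\gamma_E+\kappa+\mathbb EO_-+\log\mathbb Ee^{-O_+}-\log(2\pi^2).$$

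**Theorem 2.3 (Speed).** *Under (A) and (NL),*
$$v_N=-\frac{\pi^2\sigma^2}{2\big(\log N+3\log\log N+c+o(1)\big)^2}.$$

**Theorem 2.4 (Generating function).** *Under (A) and (NL), for every $\beta<1$ with $\beta\neq0$,*
$$v_N(\beta)=-\frac{\pi^2\sigma^2}{2\big(\log N+3\log\log N+c-\gamma_E-\psi(1-\beta)+o(1)\big)^2}.$$

Theorem 2.3 contains (1.2). Together the two theorems give (1.3), because $-\gamma_E-\psi(1-\beta)=\sum_{n\ge2}\zeta(n)\beta^{n-1}$.

### 2.3 Proof of Theorems 2.3 and 2.4

Jensen's inequality gives $v_N(-\beta)\le v_N\le v_N(\beta)$ for $\beta>0$. So Theorem 2.3 follows from Theorem 2.4 by letting $\beta\downarrow0$. With
$$L_N=\log\frac{N\log^3N}{\pi^2\sigma^2\nu},$$
Theorem 2.4 is equivalent to
$$v_N(\beta)=-\varepsilon(L_N)+\frac{\pi^2\sigma^2}{L_N^3}\big(\chi-\psi(1-\beta)+o(1)\big). \tag{2.5}$$

We use two estimates proved in Section 3. In both, $\mathcal K$ is the branching random walk in the moving frame, without selection, killed on $(-\infty,0)$.

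**Proposition 2.5 (Tightness).** *Let $\mathcal W$ be either $\mathcal K$, or $\hat X$ with $L=L_N$. If $\tilde Z(\mathcal W_0)\le2$, then $\sqrt L\,Y(\mathcal W_T)\to0$ in probability, and for large $L$,*
$$\mathbb P\big(\tilde Z(\mathcal W_T)>e^A\big)\le C(1+A)e^{-(1-C\delta)A}\qquad\text{for all }A\ge0.$$

**Proposition 2.6 (Cost of selection).** *Let $0<\gamma<1/2$, $L=L_N+\log(1-\gamma)$ and $\delta\le\delta_0(\gamma)$. Suppose that $\mathcal K_0\subset[\delta L/2,(1-\delta/2)L]$ and $Z(\mathcal K_0)\to1$. Then there are a subpopulation $\mathcal X$ of $\mathcal K$, obtained by adapted deletion and never exceeding $N$ particles, an event $E$ and a variable $\Delta\ge0$ such that*
$$Z\big(\mathcal X_T\cap[3\delta L,(1-3\delta)L]\big)=Z(\mathcal K_T)-\Delta\quad\text{outside }E,$$
*and $\mathbb P(E)+\mathbb E\Delta\le C_\gamma\delta^{3/2}$ for large $N$.*

We also need the following identity, which is checked by differentiating in $z$:
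$$\varphi_\beta(z):=\frac{z^\beta-1}\beta=\frac1{\Gamma(1-\beta)}\int_0^\infty(e^{-\lambda}-e^{-\lambda z})\,\lambda^{-1-\beta}\,d\lambda. \tag{2.6}$$

Both bounds come from iterating over blocks of length $T$. Suppose that $\Phi$ satisfies $\Phi(X+y)=\Phi(X)+y$ and $\max X\le\Phi(X)+C_N$. Suppose also that $\mathbb E\varphi_\beta(e^{\Phi(\hat X_T)})\le u$ for every $N$-point configuration $X_0$ with $\Phi(X_0)=0$, where $1+\beta u>0$. The Markov property then gives, for either sign of $\beta$,
$$v_N(\beta)\le-\varepsilon(L)+\frac{\log(1+\beta u)}{\beta T}. \tag{2.7}$$
If instead $\max X\ge\Phi(X)$ and the expectations are at least $u$, the reverse inequality holds. Since $\delta/T\sim\pi^2\sigma^2/L^3$, it suffices to obtain $u=\delta(\chi-\psi(1-\beta))+o(\delta)$ in both directions, letting first $N\to\infty$ and then $\delta\to0$.

#### 2.3.1 Upper bound

Take $L=L_N$ and define $\Phi(X)$ by $\tilde Z(X-\Phi(X))=1$. The logarithm of the weight in $\tilde Z$ has slope $1+O(L^{-1/2})$ everywhere. Thus $\Phi$ is well defined, $\max X\le\Phi(X)+L$, and
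$$\Phi(X)=\big(1+O(L^{-1/2})\big)\log\tilde Z(X).$$

Let $\Phi(X_0)=0$, so that $Z(X_0)\le1$ and $Y(X_0)\le L^{-1/2}$. By Proposition 2.5, along a subsequence, $Z(\hat X_T)$ and $e^{\Phi(\hat X_T)}$ converge in law to the same finite variable $Z_\infty$.

Consider
$$\Pi_t=\prod_{x\in X_t}\big(1-q^+(x+\varepsilon(\ell^+)t)\big).$$
Deleting particles increases this product, and there are $N$ parents in each generation. Theorem 2.2 therefore gives $\mathbb E\Pi_T\ge(1-\mu)^{NT}\Pi_0$.

By the definition of $L_N$, we have $\mu NT\to(1+\eta)\delta e^{-a}$. By (2.4), $\liminf\Pi_0\ge\exp(-e^{-a})$. Applying (1.7) and (2.4) at time $T$, and then letting $\eta\to0$, we get
$$\mathbb E\exp\big(-e^{-a-\delta(a+\chi-1)}Z_\infty\big)\ge\exp\big(-(1+\delta)e^{-a}\big)\qquad\text{for all }a\in\mathbb R. \tag{2.8}$$

Equivalently, $\mathbb Ee^{-\lambda Z_\infty}\ge\exp(-(b_\delta\lambda)^{1/(1+\delta)})$, where
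$$b_\delta=(1+\delta)^{1+\delta}e^{\delta(\chi-1)}=e^{\delta\chi+O(\delta^2)}.$$
The lower bound is the Laplace transform of a positive stable law, whose moment of order $\beta$ is $b_\delta^\beta\,\Gamma(1-\beta-\beta\delta)/\Gamma(1-\beta)$ for small $\delta$. By (2.6),
$$\mathbb E\varphi_\beta(Z_\infty)\le\delta\big(\chi-\psi(1-\beta)\big)+O_\beta(\delta^2).$$

For small $\delta$, Proposition 2.5 makes the positive parts of $\varphi_\beta(e^{\Phi(\hat X_T)})$ uniformly integrable. Fatou's lemma handles the negative parts. So the same bound holds for $\limsup\mathbb E\varphi_\beta(e^{\Phi(\hat X_T)})$, and (2.7) proves the upper bound in (2.5).

#### 2.3.2 Lower bound

Take $L=L_N+\log(1-\gamma)$. Constants may now depend on $\gamma$.

**Step 1: the killed process.** Let $\mathcal K_0$ be as in Proposition 2.6. By Proposition 2.5, $Y(\mathcal K_T)\to0$ in probability, and $Z(\mathcal K_T)$ has a subsequential limit $Z_\infty$ in law. For $\eta<1/4$ put
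$$y=\delta(|a+\chi|+1),\qquad y_t=y+\big(\varepsilon(L)-\varepsilon(\ell^-)\big)t.$$
By (1.7), $y_t\ge0$ for $t\le T$. Hence $q^-(\cdot-y_t)$ vanishes at killed particles, and $\prod_{x\in\mathcal K_t}(1-q^-(x-y_t))$ is a supermartingale. Using (2.4) and letting $\eta\to0$ gives
$$\mathbb E\exp\big(-e^{-a-y-\delta(a+\chi)}Z_\infty\big)\le\exp(-e^{-a-y}).$$
Given $\lambda>0$, choose $a$ with $a+y+\delta(a+\chi)=-\log\lambda$. Then $|a+\log\lambda|\le C\delta(1+|\log\lambda|)$, so
$$\mathbb Ee^{-\lambda Z_\infty}\le\exp\Big(-\lambda\,e^{\delta(\chi-\log\lambda)-C\delta^2(1+|\log\lambda|)}\Big). \tag{2.9}$$
Taking $\lambda=1/\delta$ shows that $\mathbb P(Z_\infty\le1/2)\le e^{-1/(4\delta)}$ for small $\delta$. Proposition 2.6 then gives, for large $N$,
$$\mathbb P\Big(Z\big(\mathcal X_T\cap[3\delta L,(1-3\delta)L]\big)<1/5\Big)\le C\delta^{3/2}. \tag{2.10}$$

**Step 2: a monotone position.** Define
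$$\bar w(x)=w\big(\min(x,(1-\delta)L)\big)\mathbf 1_{x\ge\delta L},\qquad\Psi(X)=\max\Big\{y:\sum_{x\in X}\bar w(x-y)\ge1\Big\}.$$
For large $L$, $\bar w$ is nondecreasing and $N\max\bar w\ge1$. So $\Psi$ is monotone, finite on $N$-point configurations, and at most $\max X$. Since $J\ge1$, it decreases by at most $B$ per generation.

Let $\Psi(X_0)=0$. Delete the particles below $\delta L$, and move those above $(1-\delta)L$ down to that point. Each remaining weight is at most $Le^{-\delta L}$. Further deletions therefore produce $\mathcal K_0\preceq X_0$ with $Z(\mathcal K_0)\to1$.

Put $W_N=e^{\Psi(\hat X_T)}$. Uniformly for $x\in[2\delta L,(1-2\delta)L]$ and $|y|\le\sqrt L$,
$$\bar w(x-y)=(1+o(1))\,e^{-y}w(x). \tag{2.11}$$
By Lemma 1.1 and Proposition 2.6, we can thus couple the processes so that
$$W_N\ge Z(\mathcal K_T)-\Delta-o_{\mathbb P}(1)\quad\text{outside }E. \tag{2.12}$$

**Step 3: the left tail.** For an integer $1\le m\le L^4$, let $N'=\lfloor N/m\rfloor$, with associated length $L'$ and weight $w'$. Then $L'=L-\log m+o(1)$, and $w'=(1+o(1))mw$ on $\mathcal K_0$. Split $\mathcal K_0$ into $m$ groups, each of $w'$-weight $1+o(1)$.

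Apply Proposition 2.6 independently to each group, with parameters $N'$, $L'$ and the same $T$. The union of the $m$ subpopulations never exceeds $N$ particles, so Lemma 1.1 applies to it. By (1.7), the two moving frames differ at time $T$ by $\delta\log m+o(1+\log m)$.

If one group avoids the event in (2.10), then (2.11) gives $\Psi(\hat X_T)\ge-2\log m-2$. Hence, for large $N$ and all such $m$,
$$\mathbb P\big(W_N<e^{-2}m^{-2}\big)\le(C\delta^{3/2})^m.$$
We also have $W_N\ge e^{-BT}$, with $T\le CL^3$. It follows that, for every $p>0$,
$$\limsup_N\ \mathbb E\big[W_N^{-p};\,W_N<e^{-2}\big]\le C_p\delta^{3/2}. \tag{2.13}$$

**Step 4: conclusion.** Let $W\in(0,\infty]$ be a subsequential limit in law of $W_N$. Use (2.12) on $\{W_N\ge e^{-2}\}$ and (2.13) on its complement. This gives
$$\mathbb Ee^{-\lambda W}\le\mathbb Ee^{-\lambda Z_\infty}+C_p\delta^{3/2}(1+\lambda)^{-p}. \tag{2.14}$$

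Put $f_\delta(\lambda)=\delta^{-1}(e^{-\lambda}-\mathbb Ee^{-\lambda W})$. By (2.9) and (2.14),
$$\liminf_{\delta\to0}f_\delta(\lambda)\ge\lambda e^{-\lambda}(\chi-\log\lambda),$$
and $f_\delta(\lambda)\ge-C_p\lambda^{-p}$ for $\lambda\ge1$. For $\lambda\le1$, Jensen's inequality gives $\mathbb Ee^{-\lambda W}\le(\mathbb Ee^{-W})^\lambda$, so $f_\delta(\lambda)\ge-C\lambda$.

Fatou's lemma in (2.6) now yields
$$\liminf_{\delta\to0}\frac{\mathbb E\varphi_\beta(W)}\delta\ge\frac1{\Gamma(1-\beta)}\int_0^\infty(\chi-\log\lambda)e^{-\lambda}\lambda^{-\beta}d\lambda=\chi-\psi(1-\beta).$$
By (2.13), the negative parts of $\varphi_\beta(W_N)$ are uniformly integrable. So $\liminf\mathbb E\varphi_\beta(W_N)\ge\mathbb E\varphi_\beta(W)$ along the subsequence. Apply the reverse form of (2.7) to $\Psi$, and let $\gamma\to0$. This proves (2.5). □

## 3 Technical results concerning the strip

Let $I=[0,\ell]$ with $L\le\ell\le2L$, and let $\varepsilon=\varepsilon(L)$. Put $d(x)=1+\min(x,\ell-x)$ and
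$$p_tf(x)=e^{\varepsilon t}\,\mathbb E\big[f(x+S_t+\varepsilon t);\ x+S_j+\varepsilon j\in I\text{ for }0\le j\le t\big].$$
Let $\mathcal S$ be the branching random walk in the moving frame, killed outside $I$. By the definition of $S$, its mean semigroup is
$$P_tf(x):=\mathbb E_x\sum_{y\in\mathcal S_t}f(y)=e^x\,p_t(e^{-\cdot}f)(x).$$
We write $\Theta=\exp(C\delta(1+\ell-L))$, with $C$ large enough.

**Lemma 3.1 (Kernel bounds).** *For $t\le T$ and $x,z\in I$,*
$$p_td(x)\le C\Theta\,d(x),\qquad p_t1(x)\le\frac{C\Theta\,d(x)}{\min(L,1+\sqrt t)}, \tag{3.1}$$
$$p_t\mathbf 1_{[z,z+1]}(x)\le\frac{C\Theta\,d(x)\,d(z)}{\min(L,1+\sqrt t+|x-z|)^3}. \tag{3.2}$$

Summing (3.2) over $z$ gives
$$p_t(e^{-\cdot/4})(x)\le\frac{C\Theta\,d(x)}{\min(L,1+\sqrt t+x)^3}, \tag{3.3}$$
and the symmetric estimate at the endpoint $\ell$.

**Lemma 3.2 (Mean population).** *Fix $\delta$ and $\ell-L$. Uniformly for $x\in I$ and $L^{5/2}\le t\le T$,*
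$$p_t(e^{-\cdot})(x)\le\Theta\,\pi^2\sigma^2\nu\,s(x)L^{-3}+o(L^{-2}).$$

Both lemmas are proved in Section 3.3.

### 3.1 Proof of Proposition 2.1 and Theorem 2.2

*Proof of Proposition 2.1.* Statement (2.1) restates the properties of $R_-$.

For (2.2), let $n(x)=e^x\mathbb E_x\sum_{t<\tau}e^{-S_t}$, so that $\mathcal P_0n=n-1$ on $[0,\infty)$. By (1.5) and (1.6),
$$n(x)=\nu m_-\int_{[0,x]}e^zU_-(dz).$$
Thus $V=h-n/\nu$, and $\mathcal P_0V=V+1/\nu$ on $[0,\infty)$. Since $V$ is nondecreasing and $V(0)=0$, we have $\mathcal P_0V(x)\le\mathcal P_0V(0)=1/\nu$ for $x<0$. The key renewal theorem gives $e^{-x}n(x)\to\nu$, which proves (2.2).

The identity $\mathcal T_0Q=Q$ is the fixed point equation for $D$. The function $g(x)=e^xQ(-x)-x$ is continuous and $o(x)$. By (1.4),
$$\mathbb Eg(x-S_1)-g(x)=O(e^{-x/2}).$$
Stop the walk $x-S_t$ when it leaves $[K,K']$, and let $K'\to\infty$. The upper exit has probability $O(1/K')$, so its contribution vanishes. By (1.5) applied to $-S$, the expected time spent in $[K+j,K+j+1]$ is at most $C(1+j)$. Hence
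$$g(x)=\mathbb Eg(K-O_{x-K})+O(e^{-K/2}), \tag{3.4}$$
where $O_{x-K}\in[0,B]$ is the overshoot below $K$. This overshoot converges in law as $x\to\infty$. Since $K$ is arbitrary, $g$ has a finite limit $\kappa$. □

*Proof of Theorem 2.2.* Put $b=L+a$. We choose first $K$ large, then $L$ large.

**Step 1: the supersolution.** Take $k=\pi/\ell^+$, $\varepsilon=\varepsilon(\ell^+)$, and $\theta$ from Lemma 1.2. Define
$$F_0=(1+\tfrac\eta K)e^{-b}V,\qquad F(x)=k^{-1}e^{\theta x-b}\sin k(x+\rho-1+\eta),$$
$$F_1(x)=\min\big(1,(1+\tfrac\eta K)Q(x-b)\big).$$
As $L\to\infty$, locally uniformly in $u$,
$$e^{b-u}F(u)\to u+\rho-1+\eta,\qquad e^uF(b-u)\to u+\kappa+\eta.$$
By Proposition 2.1, for $u\in[K/4,4K]$, both $e^{b-u}(F_0-F)(u)$ and $e^u(F_1-F)(b-u)$ are therefore within $\eta/4$ of $\eta(u/K-1)$. They are negative on $[K/4,K/2]$ and positive on $[2K,4K]$.

Let $q^+$ equal, from left to right,
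$$F_0,\qquad\min(F_0,F),\qquad F,\qquad\min(F,F_1),\qquad F_1,$$
with breakpoints $K/4$, $4K$, $b-4K$ and $b-K/4$. By the signs just found, at each $x$ the function $q^+$ equals a piece that dominates it on $[x-B-1,x+B+1]$. By monotonicity, it suffices to check each piece where it is active.

- For $F$, (1.4) gives $\mathcal T_\varepsilon F\le\mathcal P_\varepsilon F=F$.
- For $F_0$, we have $x\le2K$. By (2.2) and the continuity of $V$, $\mathcal P_\varepsilon F_0\le F_0+(1+\eta/K+o(1))e^{-b}/\nu$. Since $F_0=o(1)$ there, this is at most $F_0+\mu(1-F_0)$.
- For $F_1$, there is nothing to prove where $F_1=1$. The remaining values of $x-b$ lie in a fixed compact set. For $r_j\in(0,1]$, the map $t\mapsto1-\prod_j(1-tr_j)$ is concave on $[0,1]$, and strictly concave when $J\ge2$. Hence $\mathcal T_0F_1<(1+\eta/K)Q(\cdot-b)$. By continuity, $\mathcal T_\varepsilon F_1\le F_1$ on that compact set for small $\varepsilon$.

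**Step 2: the subsolution.** Now take $k=\pi/\ell^-$, $\varepsilon=\varepsilon(\ell^-)$, and
$$F_0=(1-\tfrac\eta K)e^{-b}h,\qquad F(x)=k^{-1}e^{\theta x-b}\sin k(x+\rho-\eta)+e^{3(x-b)/2},$$
$$F_1(x)=(1-\tfrac\eta K)Q(x-b).$$
The signs in the overlaps are reversed, and we glue with maxima to obtain $q^-$.

- For $F$, we have $\mathcal P_\varepsilon F-F\ge(e^{\Lambda(3/2)}-1)e^{3(x-b)/2}$, with $\Lambda(3/2)>0$. For $K$ large this exceeds the quadratic term in (1.4), which is at most $C(b-x)^2e^{2(x-b)}$.
- For $F_0$ and $0\le x\le2K$, monotonicity of $R_-$ gives $\mathcal P_\varepsilon h\ge e^\varepsilon h\ge h+\varepsilon m_-$. The gain, of order $\varepsilon e^{-b}$, exceeds the quadratic term $O_K(e^{-2b})$. For $x<0$ there is nothing to prove.
- For $F_1$, monotonicity of $Q$ and the concavity above give $\mathcal T_\varepsilon F_1\ge\mathcal T_0F_1\ge F_1$.

**Step 3: the approximation.** In the middle region, both functions $F$ equal $e^{x-b}(s(x)+O(1))$, because $\theta-1=O(L^{-2})$ and $\ell^\pm=L+O(1)$. Elsewhere, both $q^\pm(x)$ and $w(x)$ are $O(e^{x-L})$. Since $s$ is Lipschitz, (2.4) follows. □

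### 3.2 Proof of Propositions 2.5 and 2.6

*Proof of Proposition 2.5.* Let $0\le A\le L/2$ and $\ell=L+A+B+1$. All initial particles lie below $L$.

Call *source* an initial particle in $[0,L]$, or a child in $[0,\infty)$ of a particle in $(-\infty,0)$. Sources of the second kind occur only for $\hat X$. They lie in $[0,B+1]$, and there are at most $BN$ of them per generation. Since $NT\le Ce^L$,
$$\sum_{\text{sources}}d(x)e^x\le C(1+A)e^L.$$

Let $E_A$ be the event that some particle exceeds $L+A$ by time $T$. Up to and including the first such time, every nonnegative particle descends from a source along a path in $I$. Summing (3.2) over $t\le T$ and $z\in[L+A,\ell]$ gives
$$\mathbb P(E_A)\le C\Theta(1+A)e^{-A}.$$
Negative particles contribute nothing to $Z$, and at most $Ne^{-L}\le CL^{-3}$ to $Y$. Using $s\le d$ and summing (3.1) over the sources and their birth times, we get
$$\mathbb E\big[Z(\mathcal W_T)+L\,Y(\mathcal W_T);\,E_A^c\big]\le C\Theta(1+A).$$
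Since $\tilde Z\le Z+\sqrt L\,Y$, these two bounds give the convergence of $\sqrt L\,Y$ and the tail estimate for $A\le L/2$.

For $A>L/2$, apply Markov's inequality to $\mathbb E\tilde Z(\mathcal W_T)\le Le^{\varepsilon T}Y(\mathcal W_0)\le Le^{\delta L}$. □

*Proof of Proposition 2.6.* Take $e^A=\delta^{-1/2}$ and $\ell=L+A+B+1$, so that $\Theta\to1$ as $\delta\to0$. Let $\mathcal S\subset\mathcal K$ be the process killed outside $I$. Let $\mathcal X\subset\mathcal S$ be obtained by also keeping only the $N$ rightmost children at each step. Initially there are at most $Ce^{L-\delta L/2}\le N$ particles. We will use
$$\sum_{x\in\mathcal K_0}d(x)e^x\le Ce^L,\qquad N\asymp e^L/L^3.$$

**Step 1: the upper endpoint.** The symmetric form of (3.3) gives, for large $L$,
$$\sum_{t\le T}\mathbb E\sum_{x\in\mathcal S_t}e^{x-(\ell-x)/4}\le Ce^L\,\frac{T+C_\delta L^2}{L^3}\le C\delta e^L. \tag{3.5}$$
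Let $E$ be the event that $\mathcal K$ exceeds $L+A$ by time $T$. Then $\mathbb P(E)\le C\delta e^{-A}=C\delta^{3/2}$, and $\mathcal K_T=\mathcal S_T$ outside $E$.

**Step 2: moments of the population.** Let $g(x)=e^{3x/4}$ and $G_t=\sum_{x\in\mathcal S_t}g(x)$. By (3.3), $\mathbb EG_t\le C_\delta N$ for all $t\le T$, and $\mathbb EG_t\le CN$ for $t\ge L^2$. For $t\ge L^{5/2}$ and $\delta\le\delta_0(\gamma)$, Lemma 3.2 gives
$$\mathbb E|\mathcal S_t|\le(\Theta+o(1))(1-\gamma)N\le(1-\gamma/2)N. \tag{3.6}$$

Let $f=1$ or $f=g$. The sums $\sum_{x\in\mathcal S_j}P_{t-j}f(x)$, for $0\le j\le t$, form a martingale. Families are independent and have at most $B$ members, so
$$\operatorname{Var}\sum_{x\in\mathcal S_t}f(x)\le B\sum_{j=1}^t\mathbb E\sum_{x\in\mathcal S_j}\big(P_{t-j}g(x)\big)^2.$$
By (3.3) and the inequality $L\le(1+x)(1+\ell-x)$,
$$\big(P_{t-j}g(x)\big)^2\le CL^{-6}e^\ell\,e^{x-(\ell-x)/4}.$$
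Thus (3.5) bounds both variances by $C\delta^{1/2}N^2$. For $t\ge L^{5/2}$, Chebyshev's inequality and (3.6) then give
$$\mathbb E\big[G_t^2;\,|\mathcal S_t|>N\big]\le2\operatorname{Var}G_t+2(\mathbb EG_t)^2\,\mathbb P(|\mathcal S_t|>N)\le C_\gamma\delta^{1/2}N^2. \tag{3.7}$$
For smaller $t$, the left side is at most $C_\delta N^2$.

**Step 3: the loss.** Suppose selection removes a particle at position $x$ at time $t$. Then $|\mathcal S_t|>N$ and $G_t\ge Ng(x)$. By (3.1), the descendants of this particle in $\mathcal S_T$ have expected total weight at most
$$Ce^{x-L}d(x)\le Ce^{-L}g(x)^2\le Ce^{-L}g(x)\,G_t/N.$$
Summing over the removed particles and using (3.7), we obtain
$$\mathbb E\big[Z(\mathcal S_T)-Z(\mathcal X_T)\big]\le\frac{Ce^{-L}}N\sum_{t\le T}\mathbb E\big[G_t^2;\,|\mathcal S_t|>N\big]\le C_\gamma\delta^{3/2}+o(1).$$
By (3.2), the expected weight of $\mathcal S_T$ outside $[3\delta L,(1-3\delta)L]$ is at most $C\delta^3$. So we may take $\Delta=Z(\mathcal S_T)-Z(\mathcal X_T\cap[3\delta L,(1-3\delta)L])$. □

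### 3.3 Proof of Lemmas 3.1 and 3.2

*Proof of Lemma 3.1.* Apply Lemma 1.2 with $k=\pi/(\ell+2B+4)$, so that $e^{|r|T}\le\Theta$. The function
$$\phi(x)=k^{-1}e^{(\theta-1)x}\sin k(x+B+2)$$
is comparable to $d$ on $I$, and is positive at every possible exit point. Hence $p_1\phi\le e^r\phi$, which proves the first bound in (3.1).

By this bound and the Markov property at time $t-\lfloor L^2\rfloor$, it suffices to prove the other two for $t\le L^2$. Then $\varepsilon t\le C$. We may therefore remove the drift and the exponential factor, after enlarging all intervals by a constant. We use Hoeffding's maximal inequality and the classical bounds
$$\mathbb P\Big(\min_{j\le n}(\pm S_j)\ge-y\Big)\le\frac{C(1+y)}{\sqrt n},\qquad\sup_y\mathbb P\big(S_n\in[y,y+1]\big)\le\frac C{\sqrt n}.$$
The first of these is in [Koz76], and it gives the second bound in (3.1).

For (3.2), bounded $t$ is trivial. Otherwise, split the increments into three independent parts of length about $t/3$.

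- The first part stays in the strip with probability at most $Cd(x)/\sqrt t$.
- The last part, reversed and started from $z$, does so with probability at most $Cd(z)/\sqrt t$.
- Given these two parts, the middle sum must fall in a prescribed interval of bounded length. This has probability at most $C/\sqrt t$.

If $u=|x-z|\ge C+\sqrt t$, one of the three sums has modulus at least $u/4$. For an outer part, gambler's ruin up to distance $u/8$, followed by Hoeffding's inequality, improves its bound to $Cd(\cdot)u^{-1}e^{-u^2/(Ct)}$. For the middle part, apply Hoeffding's inequality to one half and the concentration bound to the other. In each case we gain a factor $Ce^{-u^2/(Ct)}$, which yields (3.2). □

*Proof of Lemma 3.2.* Let $u_t=p_t(e^{-\cdot})$. Let $u'_t$ be the same function for the strip $[0,\ell+1]$, extended by zero. By (3.3), $u'_t=O(L^{-2})$ for $L^2\le t\le T$.

**Step 1: time reversal.** We have
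$$\int s\,u'_t\,dy=\int_0^{\ell+1}e^{-z}\,\check p_ts(z)\,dz,$$
where $\check p$ is the kernel in $[0,\ell+1]$ for the walk with steps $-S_1-\varepsilon$. With $k=\pi/(\ell+2B+5)$, put $\check\phi(y)=k^{-1}e^{(1-\theta)y}\sin k(y+B+2)$. Then $\check p_1\check\phi\le e^r\check\phi$ and $s\le(1+o(1))\check\phi$. In particular, $\check p_ts(z)\le C\Theta(1+z)$.

Fix $K>z$, and stop the associated supermartingale when the walk leaves $[0,K]$. This exit time has exponential tails uniformly in $L$, and $\check\phi\le K+C$ up to that time. The function $R_+$ is nondecreasing, so it remains superharmonic under the drift $-\varepsilon$. Since $R_+(y)\ge y$, the exit is upwards with probability at most $R_+(z)/K$. Thus
$$\check p_ts(z)\le\Theta(1+C/K)R_+(z)+o(1).$$
Letting $K\to\infty$, dominated convergence and (1.6) give
$$\int s\,u'_t\,dy\le\Theta\,\nu\sigma^2/2+o(1),\qquad L^2\le t\le T. \tag{3.8}$$

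**Step 2: smoothing.** Let $U$ be uniform on $[0,\eta]$, with $\eta<1$. Translating paths gives $u_t(y)\le e^\eta\,\mathbb Eu'_t(y+U)$. Put $n=\lfloor KL^2\rfloor$ and $n'=\lfloor L^2/K\rfloor$. Ignoring the killing during $n'$ steps, we get
$$u_t(x)\le e^{\eta+\varepsilon n'}\int u'_{t-n-n'}\,d\varpi,\qquad\varpi=p_n(x,\cdot)*\operatorname{Law}(S_{n'}+\varepsilon n'+U).$$

Under (NL), Stone's local limit theorem [Sto65] says that the rescaled density of $S_{n'}+U$ converges pointwise to the Gaussian density. By Scheffé's lemma, it also converges in total variation.

By Donsker's theorem, $p_n(x,\cdot)$, rescaled by $L$, is weakly asymptotic to $e^{\pi^2\sigma^2K/2}$ times the Dirichlet heat kernel on $[0,1]$ at time $K$. This is uniform in $x$ by compactness. Convolution with a fixed Gaussian turns weak convergence into convergence in total variation.

The sine expansion of the heat kernel now shows that
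$$\big\|\varpi-2\pi^2L^{-3}s(x)s(y)\,dy\big\|_{\rm TV}\to0$$
as first $L\to\infty$ and then $K\to\infty$. Combine this with (3.8), the bound on $u'$, and $\varepsilon n'=O(1/K)$. Letting $\eta\to0$ proves the lemma. □

## 4 Extension to the lattice case

**Theorem 4.1.** *Under (A) alone,*
$$v_N=-\frac{\pi^2\sigma^2}{2\big(\log N+3\log\log N+O(1)\big)^2}.$$
*In particular, (1.2) holds.*

*Proof.* Assumption (NL) was used only for the limits in Proposition 2.1 and for Lemma 3.2.

Without it, the equations and the inequality in Proposition 2.1 are unchanged. Overshoots are still bounded. By the standard renewal bounds and (3.4), each of $e^{-x}h(x)$, $e^{-x}V(x)$ and $e^xQ(-x)$ equals $x+O(1)$.

The overlaps in the proof of Theorem 2.2 therefore have the required signs, with $\kappa$ and $\rho$ replaced by $0$, once $\eta$ is a large enough constant. That theorem then holds with $\ell^\pm=L+a\pm C_0$ and $\mu=C_0e^{-L-a}$, where $C_0$ does not depend on $a$. We obtain (2.8) with a constant in place of $\chi$ and $1+C\delta$ in place of $1+\delta$. We also obtain (2.9) with $-C_0$ in place of $\chi$.

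By (3.3), Lemma 3.2 holds with a large constant $\nu'$ in place of $\nu$. So Proposition 2.6 holds when $L_N$ is defined with $\nu'$, which changes $L_N$ by a constant.

The arguments of Section 2.3 now give $v_N(\pm1/2)=-\varepsilon(L_N)+O(L_N^{-3})$, and $v_N$ lies between these two values. □

This covers, for example, binary branching with Bernoulli displacements of parameter $p<1/2$.

## 5 Conclusion

The $N$-BRW moves at the speed associated with an interval of length $\log N+3\log\log N+c$. Selection enters $c$ through the two overshoot laws, and the leading particles enter it through the derivative martingale.

Some questions remain open here. Bounded displacements are used to glue the barriers, so branching Brownian motion is not covered. Theorem 2.4 concerns real $\beta$, and does not by itself give convergence of the individual cumulants of order two or more. We have also not addressed the genealogy.

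## References

[BBS13] J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. *Ann. Probab.* 41:527–618, 2013.

[BD97] É. Brunet and B. Derrida. Shift in the velocity of a front due to a cutoff. *Phys. Rev. E* 56:2597–2604, 1997.

[BDMM06] É. Brunet, B. Derrida, A. H. Mueller and S. Munier. Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. *Phys. Rev. E* 73:056126, 2006.

[BDMM07] É. Brunet, B. Derrida, A. H. Mueller and S. Munier. Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. *Phys. Rev. E* 76:041104, 2007.

[BG10] J. Bérard and J.-B. Gouéré. Brunet–Derrida behavior of branching-selection particle systems on the line. *Comm. Math. Phys.* 298:323–342, 2010.

[BG11] J. Bérard and J.-B. Gouéré. Survival probability of the branching random walk killed below a linear boundary. *Electron. J. Probab.* 16:396–418, 2011.

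[BGK97] M. Broadie, P. Glasserman and S. Kou. A continuity correction for discrete barrier options. *Math. Finance* 7:325–349, 1997.

[BIM21] D. Buraczewski, A. Iksanov and B. Mallein. On the derivative martingale in a branching random walk. *Ann. Probab.* 49:1164–1204, 2021.

[BK04] J. D. Biggins and A. E. Kyprianou. Measure change in multitype branching. *Adv. in Appl. Probab.* 36:544–581, 2004.

[BK05] J. D. Biggins and A. E. Kyprianou. Fixed points of the smoothing transform: the boundary case. *Electron. J. Probab.* 10:609–631, 2005.

[Fel71] W. Feller. *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed. Wiley, 1971.

[GM10] E. Gobet and S. Menozzi. Stopped diffusion processes: boundary corrections and overshoot. *Stochastic Process. Appl.* 120:130–162, 2010. arXiv:0706.4042.

[Koz76] M. V. Kozlov. On the asymptotic behavior of the probability of non-extinction for critical branching processes in a random environment. *Theory Probab. Appl.* 21:791–804, 1976.

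[Mai16] P. Maillard. Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. *Probab. Theory Related Fields* 166:1061–1173, 2016.

[Mal18] B. Mallein. $N$-branching random walk with $\alpha$-stable spine. *Theory Probab. Appl.* 62:295–318, 2018.

[MMQ11] C. Mueller, L. Mytnik and J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. *Invent. Math.* 184:405–453, 2011.

[Sie79] D. Siegmund. Corrected diffusion approximations in certain random walk problems. *Adv. in Appl. Probab.* 11:701–719, 1979.

[Sto65] C. Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. *Ann. Math. Statist.* 36:546–551, 1965.
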